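\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,mathtools,enumitem}
\usepackage[authoryear]{natbib}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem*{PropL}{Property L}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\oP}{o_{\mathrm P}}
\newcommand{\OP}{O_{\mathrm P}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\setlist[enumerate]{label=\upshape(\roman*)}

\begin{document}

\title[Normality is necessary for the bootstrap]{Asymptotic normality is a necessary condition for consistency of the bootstrap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
If Efron's bootstrap consistently estimates the distribution of a statistic of an iid sample, then that statistic is asymptotically normal. Nothing is assumed about its form, its moments or its rate of convergence. We also give a necessary and sufficient condition for the bootstrap to remain consistent when sample means are added to the statistic, and we identify the Lipschitz functionals of the quantile process in $L^1(0,1)$ that can be bootstrapped.
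\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $X_1,\dots,X_n$ be independent and identically distributed (iid) with law $P_n$ on a Polish space $\mathbb X_n$. Both may vary with $n$. Let $X_1^*,\dots,X_n^*$ be drawn from these data with replacement. Given a measurable function $t_n:\mathbb X_n^n\to\R$ and a constant $\theta_n$, put $T_n=t_n(X_1,\dots,X_n)$ and $T_n^*=t_n(X_1^*,\dots,X_n^*)$. Any rate of convergence is absorbed into $t_n$ and $\theta_n$. The bootstrap of \citet{E79} estimates the law $H_n$ of $T_n-\theta_n$ by the conditional law $H_n^*$ of $T_n^*-T_n$ given the data. We prove that this can succeed only if $T_n$ is asymptotically normal. Writing $d_K$ for the Kolmogorov distance, and counting point masses as normal laws, Theorem \ref{thm:main} states that
\begin{equation}\label{eq:main}
d_K(H_n^*,H_n)\to0\text{ in probability}\quad\Longrightarrow\quad\inf_{b\in\R,\ \sigma\ge0}d_K\big(H_n,\mathcal N(b,\sigma^2)\big)\to0 .
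\end{equation}
Likewise, any common weak limit of $H_n$ and $H_n^*$ is normal, and for statistics with values in a separable Banach space it is Gaussian.

Normality is not sufficient, as the matching estimators of \citet{AI08} show. To state a condition that is both necessary and sufficient, call $L_n=\sum_{i=1}^n\psi_n(X_i)$ a \emph{standard sum} if
\begin{equation}\label{eq:standard}
P_n\psi_n=0,\qquad nP_n\psi_n^2=O(1),\qquad nP_n\psi_n^4\to0,
\end{equation}
and let $L_n^*=\sum_{i=1}^n\psi_n(X_i^*)$. When $T_n-\theta_n$ is tight, we show that the bootstrap is weakly consistent for $T_n+L_n$, for every standard sum $L_n$, if and only if $T_n$ is asymptotically linear in the following sense.

\begin{PropL}
There are a standard sum $L_n$ and constants $b_n$ such that
\begin{equation}\label{eq:L}
T_n-\theta_n=b_n+L_n+\oP(1)\quad\text{and}\quad T_n^*-T_n=b_n+L_n^*-L_n+\oP(1).
\end{equation}
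\end{PropL}

Consistency for $T_n$ alone forces a standard sum to account for at least the fraction $4-e-2/e\approx0.546$ of the limiting variance. This constant is sharp.

Our starting point is the theorem of \citet{BK25} that the quantile process converges in distribution in $L^1(0,1)$ exactly when the quantile function $Q$ is locally absolutely continuous and $\int_0^1\sqrt{u(1-u)}\dd Q(u)<\infty$. In their setting, a Gaussian limit, a linear representation and a consistent bootstrap always occur together. We ask how much of this association survives for an arbitrary statistic, where there is no delta-method to explain it.

Earlier necessity theorems assume that the statistic has a special structure. \citet{GZ89} and \citet{H90} treat the sample mean, and \citet{GZ90} treat the empirical process. The closest precedent for \eqref{eq:main} is \citet{M92}, who proves that bootstrap consistency and asymptotic normality are equivalent for linear statistics in triangular arrays. \citet{D93} and \citet{FS19} study directionally differentiable functions of an asymptotically Gaussian estimator. The latter show that the bootstrap is consistent precisely when the derivative is linear on the support of the limit. \citet{B97} relates bootstrap convergence to local equivariance in locally asymptotically normal models. We know of no earlier proof of \eqref{eq:main} without structural assumptions.

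Other failures of the bootstrap have been established one at a time. Examples are the sample maximum \citep{BF81}, means with nonnormal stable limits \citep{A87}, parameters on a boundary \citep{A00}, and cube root estimators with Chernoff's limit law \citep{AH05,SBW10}. In each case inconsistency follows from \eqref{eq:main} and the shape of the limit alone. Since the dimension may grow, the same applies to the largest eigenvalue of a sample covariance matrix whenever it has a Tracy--Widom limit; compare \citet{EP19}. The usual remedy is to resample $m$ observations with $m/n\to0$ \citep{PR94,BGZ97}. We also show that, for an estimator with a polynomial rate and a nonnormal limit, the $m$ out of $n$ bootstrap with $m\le n$ can be consistent only if $m/n\to0$.

A Gaussian caricature shows the mechanism. Let the data be $Z$ and the resample $Z+Z'$, with $Z$ and $Z'$ independent standard normal variables. Suppose that $f(z+Z')-f(z)$ has the same law for every $z$, with a moment generating function $M$ that is finite everywhere. Then
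\[
\log\E e^{\lambda f(z+Z')}=\lambda f(z)+\log M(\lambda).
\]
The left side is the logarithm of a Gaussian convolution of a positive function, so its second derivative is at least $-1$. Hence $\lambda f''\ge-1$ for every real $\lambda$, and $f$ is affine. Related rigidity in Gaussian shift models underlies the results of \citet{V91} and \citet{HP12}. The convexity property is classical, and is central to \citet{EL18}.

An arbitrary statistic need not be approximately a function of any fixed Gaussian process. We use instead the fact that a bootstrap sample omits a positive fraction of the observations. As a result, bootstrap expectations respond smoothly to the deletion of observations, however irregular $t_n$ is, and they satisfy a discrete form of the convexity inequality. Consistency lets us recover $T_n$ from these expectations. The logarithmic Sobolev inequality of \citet{W00} then supplies exponential moments, and convexity shows that a matrix of second differences has vanishing operator norm. We finish with a second order Poincar\'e argument, a method due to \citet{C09} and developed for Poisson processes by \citet{LPS16}.

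The results concern differences $T_n^*-T_n$ in which $T_n^*$ is computed from the resample alone. They do not restrict recentered quantities such as the norm of a bootstrapped process, and they do not apply to smoothed or parametric bootstraps.

Section \ref{sec:sub} proves a normality theorem for statistics that can be tracked from a subsample. Section \ref{sec:boot} applies it to the bootstrap and then returns to the quantile process. Appendix \ref{sec:poisson} records the facts about Poisson processes that we need.

\section{Normality of statistics tracked from a subsample}\label{sec:sub}

Extend the data to an infinite iid sequence $X_1,X_2,\dots$ with law $P_n$. We write $\rightsquigarrow$ for weak convergence and $d$ for the bounded Lipschitz metric. All results hold equally with $n$ restricted to a subsequence. Fix $p\in(0,1)$ and let $q=1-p$.

Let $m=m_n$ be positive integers with $\limsup m_n/n<p$. Let $\kappa_n$ be a Markov kernel from $\mathbb X_n^m$ to $\R$ that is symmetric in its $m$ arguments. For $l\ge m$ define the random probability measure
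\begin{equation}\label{eq:U}
U_l=\binom lm^{-1}\sum_{1\le i_1<\dots<i_m\le l}\kappa_n(X_{i_1},\dots,X_{i_m};\,\cdot\,).
\end{equation}
We call a sequence of real random variables $g_n$ a \emph{$p$-subsample statistic} if, for some such $m_n$ and $\kappa_n$, the conditional law of $g_n$ given the data is within total variation distance $\oP(1)$ of $U_n$. In words, $g_n$ can be generated by looking at only $m$ randomly chosen observations. The definition is preserved by nonrandom affine maps, which may depend on $n$.

\begin{theorem}\label{thm:core}
Let $f_n$ be a real measurable function of the data, let $g_n$ be a $p$-subsample statistic, and let $\mu_n^*$ be the conditional law of $g_n-f_n$ given the data.
\begin{enumerate}
\item Suppose that zero is a median of $f_n$, and that for some positive integer $\ell$ we have $\mu_n^*([-\ell,\ell])\ge1-q/4$ with probability tending to one. Then $(f_n)$ is tight, and each of its limit laws has an everywhere finite moment generating function.
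\item Suppose that $f_n\rightsquigarrow\mu_0$ and $d(\mu_n^*,\mu)\to0$ in probability, where $\mu$ is a nonrandom law with an everywhere finite moment generating function. Then $\mu_0$ is normal.
\end{enumerate}
\end{theorem}

The proof works with a sample of Poisson size. Let $N$ be Poisson with mean $n$ and independent of everything else, and let $\eta=\sum_{i\le N}\delta_{X_i}$. A \emph{configuration} is a finite counting measure on $\mathbb X_n$, and a \emph{functional} is a measurable real function of a configuration. Functionals may depend on $n$, and are evaluated at $\eta$ unless another argument is shown. For a set $B$ of indices, $\eta\setminus B$ is obtained by deleting the corresponding points. Define
\[
D_Au=\sum_{B\subseteq A}(-1)^{|B|}u(\eta\setminus B),\qquad\mathcal E_k(u)=\sum_{A\subseteq\{1,\dots,N\},\ |A|=k}(D_Au)^2 .
\]
In particular $D_iu=u(\eta)-u(\eta\setminus\{i\})$. Let $\nabla u$ be the vector with entries $D_iu$, and let $\nabla^2u$ be the symmetric matrix with entries $D_{ij}u$ off the diagonal and zeros on it. We write $|\cdot|$ for the Euclidean and Frobenius norms, $\|\cdot\|$ for the operator norm, and $e_j$ for the coordinate vectors. These definitions make sense at every configuration. A sequence of functionals is \emph{regular} if $\mathcal E_0(u),\dots,\mathcal E_3(u)$ are bounded uniformly over $n$ and over configurations.

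Let $\eta'$ be obtained by retaining each point of $\eta$ independently with probability $p$. For a bounded functional $h$, put $Sh(\eta)=\E[h(\eta')\mid\eta]$. We need four lemmas, of which the first describes the smoothing effect of $S$.

\begin{lemma}\label{lem:thin}
Let $h$ be a bounded functional and $u=Sh$. At every configuration:
\begin{enumerate}
\item $\mathcal E_k(u)\le(p/q)^k\sup h^2$ for all $k\ge0$.
\item If $h\ge0$ then $u(\eta\setminus B)\le q^{-|B|}u(\eta)$ for all $B$.
\item If $h\ge0$ and $|v|=1$ then $u\langle v,\nabla^2u\,v\rangle-\langle v,\nabla u\rangle^2\ge-q^{-2}u^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Hold $\eta$ fixed, and let $\xi_i$ indicate that the $i$th point is retained. Then
\[
u(\eta\setminus B)=\E\Big[h(\eta')\prod_{i\in B}\frac{1-\xi_i}{q}\Big],
\]
which gives (ii). It also gives $D_Au=\E[h(\eta')\prod_{i\in A}\chi_i]$, where $\chi_i=(\xi_i-p)/q$. The $\chi_i$ are independent, with mean zero and variance $p/q$, so (i) follows from Bessel's inequality. Since $|\chi_i|\le1/q$, the Cauchy--Schwarz inequality yields
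\[
\langle v,\nabla u\rangle^2\le u\,\E\Big[h(\eta')\Big(\sum_iv_i\chi_i\Big)^2\Big]\le u\big(\langle v,\nabla^2u\,v\rangle+q^{-2}u\big),
\]
which is (iii).
\end{proof}

The second lemma places conditional expectations of functions of $g_n$ in the range of $S$, up to a negligible error. For a configuration $\omega$ with at least $m$ points, let $\kappa_\omega$ be the average of $\kappa_n$ over the subsets of $\omega$ of size $m$. For smaller configurations let $\kappa_\omega=\delta_0$. For bounded Borel $\phi:\R\to\R$ define
\[
h_\phi(\omega)=\int\phi\dd\kappa_\omega,\qquad u_\phi=Sh_\phi .
\]
At each configuration, $\phi\mapsto u_\phi$ is integration against a probability measure. Each $u_\phi$ is regular by Lemma \ref{lem:thin}(i).

\begin{lemma}\label{lem:poissonize}
For every bounded Borel $\phi$ we have $u_\phi=\E[\phi(g_n)\mid X_1,\dots,X_n]+\oP(1)$.
\end{lemma}
\begin{proof}
Write $V_l=\int\phi\dd U_l$. Given its size, $\eta'$ is a uniformly chosen subset of $\eta$, and that size is at least $m$ with probability tending to one. Therefore $u_\phi=V_N+\oP(1)$, and it remains to compare $V_N$ with $V_n$.

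The sequence $(V_l)_{l\ge m}$ is a reverse martingale of $U$-statistics. By Hoeffding's decomposition,
\[
\E(V_l-V_n)^2=|\Var V_l-\Var V_n|,\qquad\Var V_l=\sum_{k=1}^m\binom mk\binom lk^{-1}v_k,
\]
where $v_k\ge0$ does not depend on $l$ and $\sum_kv_k\le\sup\phi^2$. Let $|l-n|\le n^{2/3}$. For large $n$ the coefficient of $v_k$ is at most $(m/l)^k\le p^k$. For fixed $k$, the ratio $\binom nk/\binom lk$ tends to one uniformly in $l$. Hence $\E(V_l-V_n)^2\to0$ uniformly over these $l$. Finally, $N$ is independent of the $X_i$ and lies in this range with probability tending to one.
\end{proof}

The third lemma allows approximate identities between regular functionals to be differentiated.

\begin{lemma}\label{lem:regular}
Let $u$ and $w$ be regular.
\begin{enumerate}
\item If $\Theta:\R^2\to\R$ is smooth then $\Theta(u,w)$ is regular.
\item If $u\to0$ in probability then $\E|\nabla u|^2+\E|\nabla^2u|^2\to0$.
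\end{enumerate}
\end{lemma}
\begin{proof}
Put $y=(u,w)$. The functional $\Theta(y)$ is uniformly bounded. For $1\le|A|\le3$ and $s\in[0,1]^A$ let
\[
y(s)=\sum_{B\subseteq A}(-1)^{|B|}D_By\prod_{i\in B}s_i .
\]
This multiaffine function equals $y(\eta\setminus B)$ at the vertex corresponding to $B$, so it stays in a fixed compact set. Up to sign, $D_A\Theta(y)$ is the integral over the cube of the mixed partial derivative of $\Theta(y(s))$ in all its variables. The chain rule gives
\[
|D_A\Theta(y)|\le C\sum|D_{B_1}y|\cdots|D_{B_j}y|,
\]
where the sum is over lists of $j\le3$ nonempty sets with union $A$. The number of such lists is bounded, and each list determines $A$. Squaring and summing over $A$ bounds $\mathcal E_k(\Theta(y))$, for $1\le k\le3$, by a constant multiple of $\sum_{j=1}^3(\sum_{1\le|B|\le3}|D_By|^2)^j$. This proves (i).

For each $\epsilon>0$ there is $C_\epsilon$ such that $j+2\binom j2\le\epsilon\binom j3+C_\epsilon$ for all $j\ge0$. Lemma \ref{lem:A2}(i) then gives $\E|\nabla u|^2+\E|\nabla^2u|^2\le\epsilon\,\E\mathcal E_3(u)+C_\epsilon\E u^2$, which proves (ii).
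\end{proof}

The fourth lemma is the form of the second order Poincar\'e inequality that we need.

\begin{lemma}\label{lem:second}
Let $w$ be regular. Suppose that $|\nabla w|\le K$ and $\|\nabla^2w\|\le\epsilon$ with probability tending to one, and that $\max_j(|D_jw|+|\nabla^2w\,e_j|)\to0$ in probability. Then, for every $t\in\R$,
\[
\limsup_{n\to\infty}\big|\E e^{\mathrm it(w-\E w)}-e^{-t^2\Var(w)/2}\big|\le3t^2(K^3\epsilon)^{1/2}.
\]
\end{lemma}
\begin{proof}
We may assume that $\E w=0$. For $s\in(0,1)$, form $\eta_s$ by retaining each point of $\eta$ with probability $s$ and adding an independent Poisson process with intensity $(1-s)nP_n$. Thus $\eta_s$ has the same law as $\eta$. Put
\[
v_s=s^{-1}\E[w(\eta_s)\mid\eta],\qquad\Gamma_s=\langle\nabla w,\nabla v_s\rangle,\qquad\Gamma=\int_0^1\Gamma_s\dd s .
\]
The difference $sD_Av_s$ is the conditional expectation of a variable that equals $D_Aw(\eta_s)$ if all points of $A$ are retained, and zero otherwise. Each point is retained with probability $s$, so the Cauchy--Schwarz inequality gives
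\begin{equation}\label{eq:vs1}
|\nabla v_s|^2\le s^{-1}\E\big[|\nabla w(\eta_s)|^2\mid\eta\big].
\end{equation}
Also, $s\nabla^2v_s$ is the conditional expectation of a principal submatrix of $\nabla^2w(\eta_s)$, padded with zeros. Hence
\begin{equation}\label{eq:vs2}
\|\nabla^2v_s\|\le s^{-1}\E\big[\|\nabla^2w(\eta_s)\|\mid\eta\big],
\end{equation}
and the same holds for the Frobenius norm. By regularity and \eqref{eq:vs1}, $|\Gamma_s|\le Cs^{-1/2}$ everywhere and $\limsup_n(\E\Gamma_s^2)^{1/2}\le K^2s^{-1/2}$.

Deleting the $j$th point changes $\Gamma_s$ to $\sum_{i\ne j}(D_iw-D_{ij}w)(D_iv_s-D_{ij}v_s)$. Therefore
\[
D_j\Gamma_s=D_jw\,D_jv_s+(\nabla^2w\,\nabla v_s)_j+(\nabla^2v_s\,\nabla w)_j-\langle\nabla^2w\,e_j,\nabla^2v_s\,e_j\rangle .
\]
Fix $s$ and view the four terms as vectors indexed by $j$. Their norms are uniformly bounded. Those of the first and last tend to zero in probability. By \eqref{eq:vs1} and \eqref{eq:vs2}, each middle term has norm at most $K\epsilon/s+\oP(1)$. The Poincar\'e inequality in Lemma \ref{lem:A2}(i) now gives
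\[
\limsup_n(\Var\Gamma_s)^{1/2}\le\min\{K^2s^{-1/2},\,2K\epsilon/s\}\le(2K^3\epsilon)^{1/2}s^{-3/4}.
\]
By Minkowski's inequality and the reverse Fatou lemma, $\limsup_n(\Var\Gamma)^{1/2}\le6(K^3\epsilon)^{1/2}$.

Let $\sigma^2=\Var w$ and $c(t)=\E e^{\mathrm itw}$. Taylor's theorem gives
\[
|\nabla e^{\mathrm itw}-\mathrm ite^{\mathrm itw}\nabla w|\le t^2|\nabla w|\max_j|D_jw|.
\]
Lemma \ref{lem:A2}(ii) thus shows that $\E\Gamma=\sigma^2$ and $\E[we^{\mathrm itw}]=\mathrm it\,\E[\Gamma e^{\mathrm itw}]+o(1)$, locally uniformly in $t$. It follows that $|c'(t)+t\sigma^2c(t)|\le|t|(\Var\Gamma)^{1/2}+o(1)$. To finish, substitute this bound into
\[
c(t)-e^{-\sigma^2t^2/2}=\int_0^te^{-\sigma^2(t^2-x^2)/2}\big(c'(x)+x\sigma^2c(x)\big)\dd x.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:core}]
Step 1 proves part (i), and Steps 2--5 prove part (ii).

\smallskip
\emph{Step 1. Bound the exponential moments of $f_n$.}

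For integers $a$, let $w_a=u_\phi$ with $\phi$ the indicator of $(a,\infty)$. Let $\gamma(x)=\min\{1,\max\{0,3x-1\}\}$. Fix a positive integer $r$ and define
\[
Y=\sum_{a=-r}^{r-1}\gamma(w_a)-r,\qquad f_{n,r}=\max\{-r,\min\{f_n,r\}\}.
\]
By Lemma \ref{lem:poissonize} and the hypothesis, there is an event of probability tending to one on which, for every $a$ in the sum,
\[
w_a\le q/3\ \text{ if }a\ge f_n+\ell,\qquad 1-w_a\le q/3\ \text{ if }a<f_n-\ell .
\]
By Lemma \ref{lem:thin}(ii), $\gamma(w_a)$ equals zero in the first case and one in the second, and keeps that value when any one point is deleted. At most $2\ell$ integers $a$ fall under neither case. On this event we therefore have $|Y-f_{n,r}|\le\ell+1$ and, by Lemma \ref{lem:thin}(i),
\[
|\nabla Y|\le K_0\coloneqq6\ell\sqrt{p/q}.
\]
Everywhere, $|Y|\le r$ and $|\nabla Y|\le6r\sqrt{p/q}$.

Apply Lemma \ref{lem:A1}(iv) to $\lambda Y$ and use $x(1-e^{-x})\le x^2e^{|x|}$. For $\lambda\ne0$ we get
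\[
\frac{\mathrm d}{\mathrm d\lambda}\frac{\log\E e^{\lambda Y}}{\lambda}
\le\frac{\E\big[e^{\lambda Y}|\nabla Y|^2e^{|\lambda||\nabla Y|}\big]}{\E e^{\lambda Y}}
\le K_0^2e^{|\lambda|K_0}+o(1),
\]
uniformly on bounded sets of $\lambda$. Integration from zero, as in Herbst's argument, yields
\[
\limsup_n\log\E e^{\lambda(Y-\E Y)}\le\lambda^2K_0^2e^{|\lambda|K_0}.
\]
So for each $\lambda>0$ there is $C_\lambda$, independent of $r$, with $\limsup_n\E e^{\lambda|f_{n,r}-\E Y|}\le C_\lambda$. Since zero is a median of $f_{n,r}$, the expectation here is at least $\frac12e^{\lambda|\E Y|}$. Hence $\limsup_n\E e^{\lambda|f_{n,r}|}\le2C_\lambda^2$ for every $r$. This gives tightness, and monotone convergence gives the assertion about limit laws.

\smallskip
\emph{Step 2. Replace $f_n$ by a functional of $\eta$.}

Assume from now on the hypotheses of (ii). A \emph{test function} is a bounded smooth function on $\R$ with bounded derivatives of all orders. If $\phi$ is a test function then so is $\bar\phi(a)=\int\phi(a+z)\dd\mu(z)$, and Lemma \ref{lem:poissonize} gives
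\begin{equation}\label{eq:track}
u_\phi=\bar\phi(f_n)+\oP(1).
\end{equation}
Let $\phi_0$ be the standard normal distribution function. Then $\bar\phi_0$ has a positive derivative and maps $\R$ onto $(0,1)$. Define, at every configuration,
\[
F=\bar\phi_0^{-1}(u_{\phi_0}),\qquad R_\phi=u_\phi-\bar\phi(F).
\]
By \eqref{eq:track} and tightness, $F=f_n+\oP(1)$ and $R_\phi=\oP(1)$. We claim that
\begin{equation}\label{eq:tight}
\max_{|B|\le2}|F(\eta\setminus B)|=\OP(1).
\end{equation}
Let $\phi$ be the indicator of $\{|z|>a\}$. Since $(g_n)$ is tight, Lemma \ref{lem:poissonize} and Markov's inequality show that $\limsup_n\PP(u_\phi>q^2/2)\to0$ as $a\to\infty$. If $u_\phi\le q^2/2$, then Lemma \ref{lem:thin}(ii) gives $u_\phi(\eta\setminus B)\le1/2$ for all $|B|\le2$. In that case $u_{\phi_0}(\eta\setminus B)$ is at distance at least $\phi_0(-a)/2$ from zero and from one. This proves \eqref{eq:tight}.

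Fix a smooth odd function $\tau$ with $0\le\tau'\le1$ that is the identity on $[-1,1]$ and constant on $[2,\infty)$. For $r\ge1$ put $\tau_r(z)=r\tau(z/r)$ and $F_r=\tau_r(F)$. The function $\tau_r\circ\bar\phi_0^{-1}$ extends smoothly to $\R$, so $F_r$ is regular by Lemma \ref{lem:regular}(i). Let $\zeta$ be smooth, equal to one on $[-1/2,1/2]$, and zero outside $(-1,1)$. For a test function $\phi$, the functional
\[
\zeta(F/r)R_\phi=\zeta(F_r/r)\big(u_\phi-\bar\phi(F_r)\big)
\]
is regular and tends to zero in probability, so Lemma \ref{lem:regular}(ii) applies to it. When the maximum in \eqref{eq:tight} is at most $r/2$, its first and second differences equal those of $R_\phi$, and the first and second differences of $F_r$ equal those of $F$. Taking $r$ large, we obtain
\begin{equation}\label{eq:diff}
|\nabla F|+|\nabla^2F|=\OP(1),\qquad|R_\phi|+|\nabla R_\phi|+|\nabla^2R_\phi|=\oP(1).
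\end{equation}

\smallskip
\emph{Step 3. Show that deleting one or two points has a negligible effect.}

Fix $\lambda\in\R$. For $j\ge1$ let $\phi_j=\exp(\lambda\tau_j)$ and $\Lambda_j=\log\bar\phi_j$. The positive test function $\phi_j$ equals $e^{\lambda z}$ on $[-j,j]$. It and its first two derivatives are bounded by a multiple of $e^{|\lambda z|}$, uniformly in $j$. The moment assumption on $\mu$ therefore implies that
\begin{equation}\label{eq:Lambda}
\Lambda_j'\to\lambda\quad\text{and}\quad\Lambda_j''\to0\quad\text{uniformly on compact sets as }j\to\infty .
\end{equation}
By \eqref{eq:diff}, $\max_{|B|\le2}|R_{\phi_j}(\eta\setminus B)|=\oP(1)$. Lemma \ref{lem:thin}(ii) and \eqref{eq:tight} then give, for each $j$,
\[
\max_{|B|\le2}\Lambda_j(F(\eta\setminus B))-\Lambda_j(F)\le2\log(1/q)+\oP(1).
\]
In view of \eqref{eq:tight} and \eqref{eq:Lambda}, we may let $j\to\infty$ after $n\to\infty$ to obtain
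\[
\max_{|B|\le2}\lambda\big(F(\eta\setminus B)-F\big)\le2\log(1/q)+\oP(1).
\]
Since $\lambda$ can be arbitrarily large and of either sign,
\begin{equation}\label{eq:delta}
\delta\coloneqq\max_{|B|\le2}|F(\eta\setminus B)-F|=\oP(1).
\end{equation}

\smallskip
\emph{Step 4. Bound $\nabla F$ and the operator norm of $\nabla^2F$.}

Let $\Theta:\R\to\R$ be smooth. We have $F(\eta\setminus\{i,j\})=F-D_iF-D_jF+D_{ij}F$ and $|D_{ij}F|\le3\delta$. When $|F|\le r$ and $\delta\le1$, Taylor's theorem gives
\begin{align*}
|D_i\Theta(F)-\Theta'(F)D_iF|&\le C\delta|D_iF|,\\
|D_{ij}\Theta(F)-\Theta'(F)D_{ij}F-\Theta''(F)D_iF\,D_jF|&\le C\delta\big(|D_{ij}F|+|D_iF\,D_jF|\big),
\end{align*}
where $C$ depends only on $\Theta$ and $r$. The diagonal of $\nabla F\nabla F^\top$ has norm at most $\delta|\nabla F|$. By \eqref{eq:diff} and \eqref{eq:delta},
\begin{equation}\label{eq:chain}
\begin{split}
\nabla\Theta(F)&=\Theta'(F)\nabla F+\oP(1),\\
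\nabla^2\Theta(F)&=\Theta'(F)\nabla^2F+\Theta''(F)\nabla F\nabla F^\top+\oP(1),
\end{split}
\end{equation}
with errors measured in $|\cdot|$. When $\Theta=\bar\phi$, \eqref{eq:diff} allows us to replace the left sides by $\nabla u_\phi$ and $\nabla^2u_\phi$.

Choose $t>0$ at which the characteristic function $\hat\mu$ is nonzero. For the two test functions $\cos(tz)$ and $\sin(tz)$, the squares of $\bar\phi'$ add up to the constant $t^2|\hat\mu(t)|^2$. So \eqref{eq:chain} and Lemma \ref{lem:thin}(i) provide a constant $K$ such that
\begin{equation}\label{eq:K}
\PP(|\nabla F|\le K)\to1 .
\end{equation}
Next apply Lemma \ref{lem:thin}(iii) to $u_{\phi_j}$, substitute \eqref{eq:chain}, and divide by $\bar\phi_j(F)^2$. Uniformly over unit vectors $v$,
\[
\Lambda_j'(F)\langle v,\nabla^2F\,v\rangle+\Lambda_j''(F)\langle v,\nabla F\rangle^2\ge-q^{-2}+\oP(1).
\]
Let $j\to\infty$ after $n\to\infty$, using \eqref{eq:diff} and \eqref{eq:Lambda}. This gives $\min_{|v|=1}\lambda\langle v,\nabla^2F\,v\rangle\ge-q^{-2}+\oP(1)$ for every real $\lambda$. Since $\nabla^2F$ is symmetric,
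\begin{equation}\label{eq:op}
\|\nabla^2F\|=\oP(1).
\end{equation}

\smallskip
\emph{Step 5. Identify the limit.}

Fix $r$. We have $|D_jF_r|\le|D_jF|\le\delta$ for all $j$. From \eqref{eq:chain} with $\Theta=\tau_r$, together with \eqref{eq:delta}, \eqref{eq:K} and \eqref{eq:op}, we get
\[
\|\nabla^2F_r\|\le r^{-1}K^2\sup|\tau''|+\oP(1),\qquad\max_j|\nabla^2F_r\,e_j|=\oP(1).
\]
Thus Lemma \ref{lem:second} applies to $F_r$ with $\epsilon=(1+K^2\sup|\tau''|)/r$. Let $Z\sim\mu_0$ and $Z_r=\tau_r(Z)$. Since $F_r$ is bounded and $F_r\rightsquigarrow Z_r$,
\[
\big|\E e^{\mathrm it(Z_r-\E Z_r)}-e^{-t^2\Var(Z_r)/2}\big|\le Ct^2r^{-1/2},
\]
with $C$ independent of $r$. The Poincar\'e inequality and \eqref{eq:K} give $\Var Z_r\le K^2$, so $Z$ has finite variance. Letting $r\to\infty$ shows that $Z$ is normal.
\end{proof}

The moment condition in part (ii) cannot be dropped. Let the $X_i$ be Bernoulli with mean $1/n$, and let $f_n$ indicate that the data contain no success. Let $\pi(z)=e^{-|z|}/2$. Draw $\lceil2n/3\rceil$ observations without replacement, count their successes $k$, and generate $g_n$ from the density $\pi(z)+(-1/2)^k(\pi(z-1)-\pi(z))$. This is nonnegative because $e<3$. The conditional mean of $(-1/2)^k$ is $f_n+\oP(1)$, so $\mu_n^*$ converges to the law with density $\pi$. Yet $f_n$ has a Bernoulli limit. For a consistent bootstrap the laws $\mu$ and $\mu_0$ coincide, and part (i) supplies the moments required by part (ii).

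\section{The bootstrap}\label{sec:boot}

Section \ref{sec:prelim} connects the bootstrap with Theorem \ref{thm:core}, and Section \ref{sec:normal} proves \eqref{eq:main}. Sections \ref{sec:suff} and \ref{sec:nec} treat Property L. Section \ref{sec:quantile} treats the quantile process.

\subsection{Preliminary discussion}\label{sec:prelim}

We use the notation of Section \ref{sec:intro}, and put $p_0=1-e^{-1}$. The bootstrap is \emph{weakly consistent} for $T_n$ if $d(H_n^*,H_n)\to0$ in probability. When a standard sum is added to $T_n$, the centering $\theta_n$ is left unchanged.

\begin{lemma}\label{lem:efron}
For every $p\in(p_0,1)$, $T_n^*$ is a $p$-subsample statistic. The same is true of any statistic of at most $n$ draws with replacement from the data.
\end{lemma}
\begin{proof}
Choose $m_n$ with $m_n/n\to(p_0+p)/2$. Let $I_1,\dots,I_n$ be iid uniform on $\{1,\dots,n\}$, and let $A$ be the set of their values. Then $|A|/n\to p_0$ in probability. Given $x_1,\dots,x_m$, generate a real number as follows. If $|A|>m$, return zero. Otherwise choose a uniformly random injection $\iota:A\to\{1,\dots,m\}$ and return $t_n(x_{\iota(I_1)},\dots,x_{\iota(I_n)})$. This defines a symmetric kernel $\kappa_n$.

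The averaging in \eqref{eq:U} with $l=n$ turns $\iota$ into a uniformly random injection of $A$ into $\{1,\dots,n\}$. Such a relabeling preserves both $|A|$ and the law of $(I_1,\dots,I_n)$. Hence $U_n$ is within total variation distance $\PP(|A|>m)\to0$ of the conditional law of $T_n^*$. With fewer draws, the set $A$ is only smaller.
\end{proof}

\subsection{Necessity of asymptotic normality}\label{sec:normal}

Our main result is stated so as to include other resampling schemes. By Lemma \ref{lem:efron}, Efron's bootstrap is covered with $c_n=1$.

\begin{theorem}\label{thm:main}
Let $T_n$ be any real statistic, and let $H_n$ be the law of $T_n-\theta_n$. Let $T_n^*$ be its bootstrap version or, more generally, any $p$-subsample statistic for some $p<1$. Let $c_n$ be positive constants bounded away from zero and infinity, and let $H_n^*$ be the conditional law of $c_n(T_n^*-T_n)$ given the data.
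\begin{enumerate}
\item If $H_n\rightsquigarrow\mu$ and $d(H_n^*,H_n)\to0$ in probability, then $\mu$ is normal.
\item If $d_K(H_n^*,H_n)\to0$ in probability, then $d_K(H_n,\mathcal N(b_n,\sigma_n^2))\to0$ for some $b_n\in\R$ and $\sigma_n\ge0$.
\end{enumerate}
\end{theorem}
\begin{proof}
We may pass to subsequences, and so assume that $c_n\to c\in(0,\infty)$. Let $a_n$ be a median of $T_n$. For $s_n>0$ put
\[
f_n=\frac{T_n-a_n}{s_n},\qquad g_n=\frac{T_n^*-a_n-(a_n-\theta_n)/c_n}{s_n}.
\]
Then $g_n$ is a $p$-subsample statistic. The map $x\mapsto(x-a_n+\theta_n)/s_n$ sends $H_n$ to the law of $f_n$, and sends $H_n^*$ to the conditional law of $c_n(g_n-f_n)$.

For (i), take $s_n=1$ and a subsequence along which $a_n-\theta_n$ converges. Then $f_n\rightsquigarrow\mu_0$, a translate of $\mu$. The conditional law of $g_n-f_n$ converges in probability to the image of $\mu_0$ under $x\mapsto x/c$. Theorem \ref{thm:core}(i) applies for large $\ell$ and shows that $\mu_0$ has an everywhere finite moment generating function. Theorem \ref{thm:core}(ii) then shows that $\mu_0$ is normal.

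For (ii), let $s_n^0$ be the smallest $s\ge0$ with $\PP(|T_n-a_n|\le s)\ge1-q/5$. For any positive $s_n\ge s_n^0$, the hypothesis of Theorem \ref{thm:core}(i) holds with $\ell\ge\sup_n1/c_n$, so $(f_n)$ is tight. We may assume that $s_n^0$ is always positive or always zero.

In the first case take $s_n=s_n^0$ and a subsequence along which $f_n\rightsquigarrow\mu_0$. As above, $\mu_0$ is normal. Zero is a median of $\mu_0$, and $\PP(|f_n|>1/2)>q/5$ for all $n$, so $\mu_0$ is not a point mass. Its distribution function is therefore continuous, and the convergence holds in $d_K$.

In the second case take $s_n>0$ so small that $\PP(0<|T_n-a_n|\le ns_n)\le1/n$. Tightness gives $\PP(|f_n|>n)\to0$, and so $\PP(T_n=a_n)\to1$. The assertion holds with $\sigma_n=0$.
\end{proof}

Two consequences were announced in Section \ref{sec:intro}. First, suppose that $T_n$ takes values in a separable Banach space, that $T_n-\theta_n\rightsquigarrow Z$, and that $T_n^*-T_n\rightsquigarrow Z$ conditionally on the data in probability. Applying part (i) to each continuous linear functional shows that $Z$ is Gaussian.

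Second, suppose that $n^\alpha(\hat\theta_n-\theta)$ has a nonnormal limit, where $\alpha>0$. Let $\hat\theta_m^*$ be computed from $m\le n$ draws with replacement. If the conditional law of $m^\alpha(\hat\theta_m^*-\hat\theta_n)$ converges in probability to the same limit, then $m/n\to0$. Otherwise part (i) would apply along a subsequence, with $c_n=(m/n)^\alpha$.

From here on, $T_n^*$ is Efron's bootstrap version of $T_n$ and $c_n=1$.

\subsection{Sufficiency of Property L}\label{sec:suff}

This direction is classical, and we include it for completeness.

\begin{theorem}\label{thm:suff}
If $T_n$ has Property L then the bootstrap is weakly consistent for $T_n+L_n$, for every standard sum $L_n$.
\end{theorem}
\begin{proof}
Standard sums form a linear space. By \eqref{eq:L}, it suffices to prove weak consistency for a standard sum $L_n$ centered at zero. Let $\sigma_n^2=nP_n\psi_n^2$. Given the data, $L_n^*-L_n$ is a sum of $n$ centered iid variables. By \eqref{eq:standard}, their variances add up to $\sum_i\psi_n(X_i)^2-L_n^2/n=\sigma_n^2+\oP(1)$. Their fourth moments add up to at most $16\sum_i\psi_n(X_i)^4=\oP(1)$. Lyapunov's theorem shows that the law of $L_n$ and the conditional law of $L_n^*-L_n$ are both within distance $\oP(1)$ of $\mathcal N(0,\sigma_n^2)$.
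\end{proof}

\subsection{Necessity of Property L}\label{sec:nec}

Let $\rho=(1-2p_0^2)/(1-p_0)=4-e-2/e$.

\begin{theorem}\label{thm:nec}
Assume that $T_n-\theta_n$ is tight.
\begin{enumerate}
\item If the bootstrap is weakly consistent for $T_n$ and $H_n\rightsquigarrow\mathcal N(b,\sigma^2)$, then $T_n-\theta_n=b+L_n+R_n+\oP(1)$ for a standard sum $L_n$ and random variables $R_n$ with $\limsup\E R_n^2\le(1-\rho)\sigma^2$.
\item If the bootstrap is weakly consistent for $T_n+L_n$ for every standard sum $L_n$, then $T_n$ has Property L.
\end{enumerate}
\end{theorem}

We use two lemmas. Both assume the hypotheses of part (i), and in both we put $f_n=T_n-\theta_n$, $g_n=T_n^*-\theta_n$ and $\mu=\mathcal N(b,\sigma^2)$. The chaos projections $\Pi_k$ are described in Lemma \ref{lem:A1}.

\begin{lemma}\label{lem:linear}
There are functionals $W_n$ and a standard sum $L_n$ such that $W_n=f_n+\oP(1)$, $\sup_n\E W_n^4<\infty$ and $\E(\Pi_1W_n-L_n)^2\to0$.
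\end{lemma}
\begin{proof}
Let $F_r$ be as in the proof of Theorem \ref{thm:core}(ii). For fixed $r$, regularity and \eqref{eq:delta} give
\[
\E(F_r-\tau_r(f_n))^2\to0,\qquad\limsup_n\E F_r^4\le\int z^4\dd\mu(z),\qquad\E\sum_i(D_iF_r)^4\to0 .
\]
Choose $r_n\to\infty$ so slowly that these relations hold with $r=r_n$. Let $W_n=F_{r_n}$, which has the first two required properties.

Put $\psi_n^0(x)=\E[W_n(\eta+\delta_x)-W_n(\eta)]$ and $\psi_n=\psi_n^0-P_n\psi_n^0$. Lemma \ref{lem:A1}(i)--(ii) and Jensen's inequality give
\[
nP_n(\psi_n^0)^2\le\Var W_n,\qquad nP_n(\psi_n^0)^4\le\E\sum_i(D_iW_n)^4\to0 .
\]
So $\psi_n$ defines a standard sum $L_n$. Since $f_n$ is independent of $N$,
\[
nP_n\psi_n^0=\Cov(W_n,N)=\Cov\big(W_n-\tau_{r_n}(f_n),N\big)=o(\sqrt n).
\]
Finally, $\Pi_1W_n=\sum_{i\le N}\psi_n(X_i)+(N-n)P_n\psi_n^0$, and hence
\[
\E(\Pi_1W_n-L_n)^2=\E|N-n|\,P_n\psi_n^2+n(P_n\psi_n^0)^2\to0.\qedhere
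\]
\end{proof}

The next lemma reflects the tendency of resampling to inflate the variance of nonlinear terms. This is familiar from \citet{ES81} for the jackknife and from \citet{CCJ14} for the bootstrap.

\begin{lemma}\label{lem:variance}
Let $W_n$ be any functionals such that $W_n=f_n+\oP(1)$ and $(W_n^2)$ is uniformly integrable. Then $\liminf_n\E(\Pi_1W_n)^2\ge\rho\sigma^2$.
\end{lemma}
\begin{proof}
Fix $p\in(p_0,1)$ and define
\[
\Psi(W)=p^{-1}\E(\Pi_1W)^2+p^{-2}\sum_{k\ge2}\E(\Pi_kW)^2 .
\]
Then $\Psi^{1/2}$ is a seminorm that vanishes on constants and is at most $p^{-1}$ times the $L^2$ norm. Let $\phi=\tau_j$. By Lemma \ref{lem:A2}(iii), Jensen's inequality and \eqref{eq:track},
\[
\Psi(u_\phi)\le\Var h_\phi(\eta')\le\E u_{\phi^2}-(\E u_\phi)^2\to\Var\phi(Z+Z')\le2\sigma^2,
\]
where $Z$ and $Z'$ are independent with law $\mu$. The last inequality holds because $\phi$ is $1$-Lipschitz. By \eqref{eq:track} and uniform integrability,
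\[
\E(u_\phi-W_n-b)^2\to\E(\bar\phi(Z)-Z-b)^2,
\]
and this limit tends to zero as $j\to\infty$. Thus $\limsup_n\Psi(W_n)\le2\sigma^2$. Since $\Var W_n\to\sigma^2$, this rearranges to
\[
\liminf_n\E(\Pi_1W_n)^2\ge\frac{1-2p^2}{1-p}\,\sigma^2 .
\]
Now let $p\downarrow p_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nec}]
Part (i) follows from the two lemmas with $R_n=W_n-\E W_n-\Pi_1W_n$.

For (ii), taking $L_n=0$ and applying Theorem \ref{thm:main} shows that every limit law of $f_n=T_n-\theta_n$ is normal. By tightness their variances are at most some $V<\infty$. For a constant $b$ and a centered function $\psi$, let $y$ and $y^*$ be the two remainders in \eqref{eq:L}. Let $\Delta_n$ be the infimum of $nP_n\psi^4+\E\min\{1,|y|+|y^*|\}$ over all $b$ and all centered $\psi$ with $nP_n\psi^2\le V+1$. It suffices to show that $\Delta_n\to0$. We may therefore pass to a subsequence along which $f_n\rightsquigarrow\mathcal N(b,\sigma^2)$.

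Take $W_n$ and $L_n$ from Lemma \ref{lem:linear}, and note that $\limsup\Var L_n\le\sigma^2\le V$. The bootstrap is weakly consistent for $T_n-L_n$. By Theorem \ref{thm:main}, along a further subsequence $f_n-L_n\rightsquigarrow\mathcal N(b',\sigma'^2)$ for some $b'$ and $\sigma'$.

The functional $W_n'=W_n-\Pi_1W_n$ equals $f_n-L_n+\oP(1)$. Its square is uniformly integrable, because $W_n$ and $L_n$ have bounded fourth moments and $\Pi_1W_n-L_n\to0$ in $L^2$. Since $\Pi_1W_n'=0$ and $\rho>0$, Lemma \ref{lem:variance} applied to $T_n-L_n$ gives $\sigma'=0$. Thus $f_n-L_n\to b'$ in probability. Weak consistency for $T_n-L_n$ now gives $(T_n^*-L_n^*)-(T_n-L_n)\to b'$ in probability. Hence $\Delta_n\to0$ along this subsequence.
\end{proof}

The following example shows that $\rho$ is the best constant in (i), and that consistency for $T_n$ alone does not imply Property L. Let $P_n$ be the standard normal law on $\R\times\R^n\times\R^n$. For any sample, let $(z,v,v')$ be $\sqrt n$ times the average of its \emph{distinct} points. Put $\theta_n=0$ and
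\[
t_n=\sqrt\rho\,z+\sqrt{(1-\rho)/n}\,\langle v,v'\rangle .
\]
Then $T_n\rightsquigarrow\mathcal N(0,1)$. Consider two independent bootstrap samples, with index sets $A_1$ and $A_2$. In probability, $|A_j|/n\to p_0$ and $|A_1\cap A_2|/n\to p_0^2$. Given these sets, the $2n+1$ coordinates of $\sqrt n(\bar X,\bar X_{A_1}-\bar X,\bar X_{A_2}-\bar X)$ are iid Gaussian triples, where bars denote averages. Their covariance matrix tends to $\operatorname{diag}(1,a,a)$ with $a=1/p_0-1$. By the central limit theorem, the two copies of $T_n^*-T_n$ converge jointly to independent centered normal variables with variance
\[
\rho a+(1-\rho)(2a+a^2)=1 .
\]
So for bounded continuous $\phi$, the mean of $\int\phi\dd H_n^*$ converges to the integral of $\phi$ under $\mathcal N(0,1)$, and its variance tends to zero. The bootstrap is therefore weakly consistent. However, the second term of $T_n$ has variance $1-\rho$, and its orthogonal projection onto sums of functions of single observations has variance $(1-\rho)/n$. It is also uncorrelated with the first term. Thus $\liminf\Var(T_n-L_n)\ge1-\rho$ for every standard sum. Since $T_n-L_n$ has bounded fourth moments, subtracting a term of order $\oP(1)$ cannot lower this bound.

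\subsection{Functionals of the quantile process}\label{sec:quantile}

The last example exploits ties in the bootstrap sample. For Lipschitz functionals of the empirical quantile function, consistency for the statistic alone is already equivalent to linearity.

Let $P_n=P$ be a fixed law on $\R$. Let $Q$, $Q_n$ and $Q_n^*$ be the quantile functions of $P$, the data and the bootstrap sample. Assume that $Q$ is locally absolutely continuous and that $\int_0^1\sqrt{u(1-u)}\dd Q(u)<\infty$. By Theorem 3.1 of \citet{BK25}, $G_n=\sqrt n(Q_n-Q)$ converges in distribution in $L^1(0,1)$ to a centered Gaussian element $G$. Moreover, the bounded Lipschitz distance between the conditional law of $\sqrt n(Q_n^*-Q_n)$ and the law of $G$ tends to zero in probability. The next result parallels the criterion of \citet{FS19}, but needs no directional derivative and lets the functional vary with $n$.

\begin{theorem}\label{thm:quantile}
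Under these assumptions, let $\Phi_n:L^1(0,1)\to\R$ be $1$-Lipschitz, and put $T_n=\sqrt n\,\Phi_n(Q_n)$ and $\theta_n=\sqrt n\,\Phi_n(Q)$. The bootstrap is weakly consistent for $T_n$ if and only if there are measurable functions $J_n:(0,1)\to[-1,1]$ such that
\begin{equation}\label{eq:Lstat}
T_n-\theta_n=\sqrt n\int_0^1J_n(u)\big(Q_n(u)-Q(u)\big)\dd u+\oP(1).
\end{equation}
\end{theorem}
\begin{proof}
The maps $\varphi_n(h)=\sqrt n(\Phi_n(Q+h/\sqrt n)-\Phi_n(Q))$ are $1$-Lipschitz and vanish at zero. Both conditions can be checked along subsequences. For \eqref{eq:Lstat}, this is seen by taking the infimum over $J_n$ of the expected absolute remainder truncated at one. By separability we may thus assume that $\varphi_n\to\varphi$ pointwise, and hence uniformly on compact sets. Let $E$ be the support of $G$, which is the closure of its Cameron--Martin space $\mathcal H$. We show that each condition holds exactly when $\varphi$ is linear on $E$.

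We have $T_n-\theta_n=\varphi(G_n)+\oP(1)$. If $\varphi$ is linear on $E$, the Hahn--Banach theorem represents it there by some $J$ with $|J|\le1$. Then \eqref{eq:Lstat} holds with $J_n=J$ by the continuous mapping theorem. Conversely, if \eqref{eq:Lstat} holds and $J$ is a weak-$*$ limit point of $(J_n)$, then $\varphi(G)=\int JG$ almost surely. By continuity, $\varphi$ is linear on $E$.

Let $\beta(h)$ be the distance $d$ between the laws of $\varphi(h+G)-\varphi(h)$ and $\varphi(G)$. This is a continuous function of $h$, and the cited theorem gives $d(H_n^*,H_n)=\beta(G_n)+\oP(1)$. So weak consistency is equivalent to $\beta=0$ on $E$, which holds if $\varphi$ is linear there. Conversely, suppose that $\beta=0$ on $E$. For $h\in\mathcal H$, let $\hat h(G)$ be the associated Gaussian variable, which is linear in $h$. The Cameron--Martin formula gives, for all real $\lambda$,
\[
\lambda\varphi(h)+\tfrac12\|h\|_{\mathcal H}^2+\log\E e^{\lambda\varphi(G)}=\log\E e^{\lambda\varphi(G)+\hat h(G)} .
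\]
The expectations are finite by Fernique's theorem, and the right side is convex in $h$ by H\"older's inequality. Dividing by $|\lambda|$ and letting $\lambda\to\pm\infty$ shows that $\varphi$ and $-\varphi$ are both convex on $\mathcal H$. Since $\varphi(0)=0$, it is linear on $\mathcal H$, and hence on $E$.
\end{proof}

\appendix
\section{Poisson functionals}\label{sec:poisson}

Let $\eta$ be a Poisson process with finite intensity measure $\nu$. Put $D_x^+u=u(\eta+\delta_x)-u(\eta)$, and write $D_{\mathbf x}^+=D^+_{x_1}\cdots D^+_{x_k}$ for $\mathbf x=(x_1,\dots,x_k)$. Define $\eta'$, $S$ and $\eta_s$ as in Section \ref{sec:sub}, with $\nu$ in place of $nP_n$. In the first lemma, parts (i) and (ii) are the Mecke equation and the chaos expansion \citep[Chapters 4 and 18]{LP18}. Part (iii) is Mehler's formula \citep{LPS16}, and part (iv) is due to \citet{W00}.

\begin{lemma}\label{lem:A1}
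Let $u$ be a bounded functional.
\begin{enumerate}
\item For Borel $\phi\ge0$ and $k\ge1$, $\E\sum_{|A|=k}\phi(D_Au)=\frac1{k!}\int\E\phi(D^+_{\mathbf x}u)\dd\nu^k(\mathbf x)$.
\item The square integrable functionals admit mutually orthogonal projections $\Pi_0,\Pi_1,\dots$ that sum to the identity, with $\Pi_0u=\E u$ and
\[
\Pi_1u=\int\E D_x^+u\dd(\eta-\nu)(x),\qquad\E(\Pi_ku)^2=\frac1{k!}\int(\E D^+_{\mathbf x}u)^2\dd\nu^k(\mathbf x).
\]
\item $\E[u(\eta_s)\mid\eta]=\sum_ks^k\Pi_ku$.
\item $\E[ue^u]-\E e^u\log\E e^u\le\int\E[D_x^+u\,D_x^+e^u]\dd\nu(x)=\E\langle\nabla u,\nabla e^u\rangle$.
\end{enumerate}
\end{lemma}

The second lemma lists three consequences.

\begin{lemma}\label{lem:A2}
Let $u$, $w$ and $h$ be bounded functionals.
\begin{enumerate}
\item $\E\mathcal E_k(u)=\sum_j\binom jk\E(\Pi_ju)^2$. In particular, $\Var u\le\E|\nabla u|^2$.
\item With $v_s=s^{-1}\E[w(\eta_s)\mid\eta]$, we have $\Cov(u,w)=\int_0^1\E\langle\nabla u,\nabla v_s\rangle\dd s$.
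\item $\sum_{k\ge1}p^{-k}\E(\Pi_kSh)^2=\Var h(\eta')$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), use Lemma \ref{lem:A1}(i) and expand $\E(D^+_{\mathbf x}u)^2$ by Lemma \ref{lem:A1}(ii). Polarizing the case $k=1$ and using Lemma \ref{lem:A1}(iii) gives $\E\langle\nabla u,\nabla v_s\rangle=\sum_{j\ge1}js^{j-1}\E[\Pi_ju\,\Pi_jw]$, which integrates to (ii). For (iii), we have $\E D^+_{\mathbf x}Sh=p^k\E D^+_{\mathbf x}h(\eta')$ when $\mathbf x$ has $k$ entries. Apply Lemma \ref{lem:A1}(ii) to $\eta$, and to the Poisson process $\eta'$ with intensity $p\nu$.
\end{proof}

\end{document}
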